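\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[bookmarks=false]{hyperref}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\mc#1{\mathcal{#1}}
\def\ol#1{\overline{#1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Fields of moduli with a fixed set of bad primes]{Fields of moduli of three-point covers with a fixed set of bad primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

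\begin{abstract}
We construct a finite set $S$ of primes with the following property. Among three-point covers whose monodromy group has order divisible only by primes in $S$, there are, in arbitrarily large degree, exponentially many Galois orbits of exponential size on which the Galois image contains the product of the alternating groups. Consequently, for some $c>0$ and infinitely many $m$, at least $m^c$ number fields of degree $m$ are unramified outside $S$ and have Galois group $A_m$ or $S_m$. For sets of primes containing $S$, this proves the unboundedness conjecture of Roberts and Venkatesh in a stronger form, with power growth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
A \emph{three-point cover} is a finite map $f\colon Z\to\PP^1$ of smooth, connected, projective curves over $\ol\QQ$ with no branch points other than $0$, $1$, $\infty$. The group $G_\QQ=\Gal(\ol\QQ/\QQ)$ permutes the isomorphism classes of such covers. The fixed field of the stabilizer of $f$ is its \emph{field of moduli}.

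The combinatorics of $f$ gives upper bounds for the ramification of this field. The basic one is the following.

\begin{theorem}[Beckmann \cite{Be}]\label{Tbeckmann}
The field of moduli of a three-point cover is unramified at every prime that does not divide the order of its monodromy group.
\end{theorem}

At a prime $p$ dividing the order of the group, Wewers \cite{We} proved that the ramification is tame when a $p$-Sylow subgroup has order $p$. Obus \cite{Ob} bounded the higher ramification when the group is $p$-solvable with cyclic $p$-Sylow subgroup.

This paper is about the opposite direction. Suppose the primes dividing the order of the monodromy group are confined to a finite set. How large can the fields of moduli be, and how many of them are there?

The question has a consequence that does not mention covers. Call a number field of degree $m$ \emph{full} if the Galois group of its normal closure is $A_m$ or $S_m$. For a finite set $\mc P$ of primes, let $F_{\mc P}(m)$ be the number of isomorphism classes of full fields of degree $m$ unramified outside $\mc P$. Bhargava's mass heuristic \cite{Bh}, applied with $\mc P$ fixed and $m$ growing, suggests that $F_{\mc P}(m)=0$ for large $m$. Roberts and Venkatesh proposed that fields of moduli violate this prediction.

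\begin{conjecture}[{\cite[Conjecture 1.1]{RV}}]\label{CRV}
If $\mc P$ contains the primes dividing the order of some nonabelian finite simple group, then $F_{\mc P}(m)$ is unbounded.
\end{conjecture}

They proved that many Hurwitz covers have alternating or symmetric monodromy. To obtain number fields one must specialize these covers at $\mc P$-integral points, where Hilbert's irreducibility theorem gives no information. The evidence in \cite{RV} and \cite{Ro} that the specializations remain full, and remain distinct, is computational.

\subsection{Main result}

\begin{theorem}\label{Tmain}
There exist a finite set $S$ of primes and positive integers $C$, $\delta$ such that the following holds for every sufficiently large power $n$ of $2$. There are an integer $m$ with $2^n\le m\le C^n$, and $\binom n{n/2}$ distinct $G_\QQ$-orbits $O_i$ of three-point covers of degree $\delta n$, such that:
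\begin{enumerate}[(i)]
\item Each $O_i$ has $m$ elements.
\item The monodromy group of each of these covers has order divisible only by primes in $S$.
\item The image of $G_\QQ$ in $\prod_i\Sym(O_i)$ contains $\prod_i\Alt(O_i)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{Cmain}
There exist a finite set $S$ of primes and $c>0$ such that
$$\max_{m\le X}F_S(m)\ge X^c$$
for all sufficiently large $X$. In particular, $F_{\mc P}(m)\ge m^c$ for infinitely many $m$, for every finite $\mc P\supseteq S$.
\end{corollary}

\begin{remark}
\begin{enumerate}[(i)]
\item We do not prove Conjecture \ref{CRV} for every $\mc P$. Our set $S$ is enormous, and the method says nothing about a set such as $\{2,3,5\}$. The exponent $c$ is very small, and we do not decide between $A_m$ and $S_m$.
\item The rate of growth in Corollary \ref{Cmain} goes beyond the conjecture, and it dictates the construction. Hurwitz covers with $r$ branch points have degree exponential in $r$. Power growth therefore calls for exponentially many branch loci, all with good reduction outside a fixed set. We obtain them as subsets of a large set of disjoint integral points. On $\PP^1$ such a set has bounded size, so we work on curves of growing genus.
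\item The classification of finite simple groups is used once, in Lemma \ref{Lgroups}(ii).
\end{enumerate}
\end{remark}

Several of the ideas have antecedents. Proving that Hurwitz monodromy is full by showing that it is highly transitive is the method of Dunfield--Thurston \cite{DT} and Roberts--Venkatesh \cite{RV}. Moving a branch point on a fixed curve is the construction of Kodaira and Parshin. Our specialization criterion is an elementary case of the Borel--Dwork method \cite{Dw}. That method was applied to fundamental groups of arithmetic surfaces by Ihara \cite{Ih} and Bost \cite{Bo}, and related methods were applied to Hilbert's theorem by Sprind\v zuk, Bombieri and D\`ebes (see \cite{De}). Infinite towers of curves with a split rational point were studied by Frey, Kani and V\"olklein \cite{FKV}. We build ours from Harbater's patching \cite{Ha} and the Golod--Shafarevich inequality, imposing extra relations as is done for number fields in \cite{HMR}.

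\subsection{Section-by-section summary and walkthrough}
In \S\ref{Sback} we collect the results that we quote. In \S\ref{Sspec} we give a criterion for an integer $x$ to preserve the monodromy group of a cover of an open subset of the line. The cover enters the criterion only through the radii of the $p$-adic disks over which it splits. One integer can therefore serve for infinitely many covers.

In \S\ref{Stower} we construct Galois covers $q_n\colon Y_n\to\PP^1$ over $\QQ$, of every $2$-power degree $n$, in which $0$ and $\infty$ split completely. In \S\ref{Shur} we attach to each subset $E\subset q_n^{-1}(0)$ of size $n/2$ a Hurwitz cover $\mc H_E$ of the $t$-line. It parametrizes $M_{11}$-covers of $Y_n$ branched at $E$, at one point above $\infty$, and at the moving fiber $q_n^{-1}(t)$. We show that its splitting radii are bounded below independently of $n$ and $E$. In \S\ref{Smono} we show that the $\mc H_E$ have full and independent monodromy. In \S\ref{Sproof} we specialize all of them at the same $x$ and compose with a Belyi map.

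\subsection{Notation and conventions}
We fix embeddings of $\ol\QQ$ into $\CC$ and into each $\CC_p$, and normalize $|p|_p=1/p$. Radii of $p$-adic disks are taken in $|\CC_p^\times|_p$. The ring $\mc O_\ell$ is the completion of the maximal unramified extension of $\ZZ_\ell$. Ramification at the infinite place is always allowed.

A \emph{$G$-cover} is a Galois branched cover together with an identification of its group with $G$. Isomorphisms of $G$-covers respect the action and induce the identity on the base. Three-point covers are considered without any group action. A cover \emph{splits} over a subspace if its restriction is a disjoint union of copies of that subspace. The Frattini subgroup of a pro-$2$ group $\Pi$ is $\Phi(\Pi)$.

\section{Background material}\label{Sback}

\subsection{Finite groups}
Throughout, $T$ is the Mathieu group $M_{11}$. It is simple of order $7920=2^4\cdot3^2\cdot5\cdot11$. Its outer automorphism group and its Schur multiplier are trivial, it contains a copy of $S_3$, and its involutions form a single conjugacy class $\mc C$, of size $165$ (see \cite{atlas}).

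\begin{lemma}\label{Lgroups}
\begin{enumerate}[(i)]
\item If a group surjects onto finitely many nonabelian finite simple groups, with pairwise distinct kernels, then it surjects onto their product.
\item A $6$-transitive subgroup of $S_m$ contains $A_m$.
\item There is an integer $r_1$ such that, for $j\ge r_1$, every element of $T$ is a product of $j$ involutions that generate $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is a standard consequence of Goursat's lemma. For (ii), see \cite[Chapter 4]{Ca}. For (iii), the sets of products of $2j$ involutions increase to a normal subgroup of index at most $2$, hence to $T$. So for large $j$, of either parity, every element is a product of $j$ involutions. Appending pairs $(c,c)$ ensures generation.
\end{proof}

The next theorem is due to Conway and Parker. See the appendix of \cite{FV}, and, for the form with a prescribed class, \cite[\S4]{RV} or \cite{Wo}.

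\begin{theorem}\label{TCP}
Let $G$ be a finite perfect group with trivial Schur multiplier, generated by a conjugacy class $\mc D$. For all large $r$, the Artin braid group acts transitively on the $r$-tuples in $\mc D$ that generate $G$ and have product $1$.
\end{theorem}

We also use the Golod--Shafarevich theorem \cite[Chapter I]{Se}: a pro-$2$ group presented by $d\ge1$ generators and at most $d^2/4$ relations, all lying in the Frattini subgroup of the free pro-$2$ group, is infinite.

\subsection{Tame covers}
The following facts are in \cite[Expos\'e XIII, \S2 and \S5]{SGA}. Part (iii) is Abhyankar's lemma.

\begin{prop}\label{Ptame}
Let $G$ be a finite group.
\begin{enumerate}[(i)]
\item Let $\mc V$ be the complement of finitely many disjoint sections in $\PP^1_{\mc O_\ell}$, with $\ell\nmid|G|$. Every $G$-torsor over the geometric generic fiber of $\mc V$ comes from a $G$-torsor over $\mc V$. The normalization of $\PP^1_{\mc O_\ell}$ in this torsor is smooth over $\mc O_\ell$.
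\item Let $\phi\colon\mc X\to\mc U$ be the complement of a finite \'etale divisor in a smooth proper curve over a noetherian scheme $\mc U$ on which $|G|$ is invertible. Then $R^1\phi_*G$ commutes with base change and is represented by a finite \'etale $\mc U$-scheme. Its geometric points are the isomorphism classes of $G$-torsors over the geometric fibers of $\phi$.
\item Every connected finite \'etale cover of $\Spec\mc O_\ell[[w]][1/w]$ is obtained by adjoining $w^{1/e}$, for some $e$ prime to $\ell$.
\end{enumerate}
\end{prop}

\subsection{Covers of $p$-adic disks}
An \'etale cover of a $p$-adic disk need not split. It does split over a smaller disk of controlled size, by work of Dwork--Robba \cite{DR} and L\"utkebohmert \cite{Lu}.

\begin{lemma}\label{Ldisk}
For each $p$ and $k$ there is $\kappa>0$ such that every finite \'etale cover of degree $k$ of a disk $|v|\le R$ over $\CC_p$ splits over $|v|\le\kappa R$.
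\end{lemma}

\begin{proof}
By \cite{Lu} (see also \cite[Theorem 2.4.3]{Ra}), there is $\kappa$ such that a finite \'etale cover of degree $k$ of an annulus $\epsilon\le|v|\le R$ is a disjoint union of Kummer covers over $\epsilon/\kappa\le|v|\le\kappa R$. Our cover splits near $v=0$. So for small $\epsilon$ these Kummer covers have degree $1$, and the two splittings glue.
\end{proof}

\section{A specialization criterion}\label{Sspec}

Let $N\ge1$ be an integer, and let $\Delta(t)=\prod_b(t-b)$, where $b$ runs over a nonempty finite set of integers. Put $\mc U=\Spec\ZZ[1/N][t,1/\Delta]$ and $U=\mc U_\QQ$.

\begin{prop}\label{Pspec}
Let $\mc H\to\mc U$ be finite \'etale, and let $x$ be an integer with $\Delta(x)\ne0$. Put $R_\infty=\min_b|x-b|$. Suppose that:
\begin{enumerate}[(i)]
\item No prime $\ell\nmid N$ satisfies $\ell^2\mid\Delta(x)$.
\item For each $p\mid N$, the cover $\mc H_{\CC_p}$ splits over a disk $|t-x|_p\le R_p$ contained in $U_{\CC_p}$.
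\item $R_\infty\prod_{p\mid N}R_p>1$.
\end{enumerate}
Then $G_\QQ$ and $\pi_1(U,x)$ have the same image in $\Sym(\mc H_x(\ol\QQ))$. In particular, the image of $G_\QQ$ contains the monodromy group of $\mc H(\CC)\to U(\CC)$.
\end{prop}

\begin{proof}
The Galois closure of $\mc H$ is a connected component of a fiber power of $\mc H$, so it also satisfies (ii). We may therefore assume that $\mc H$ is connected and Galois. We must show that $G_\QQ$ is transitive on the fiber over $x$.

Choose a primitive element $z$ for the function field of $\mc H$ over $\QQ(t)$ that is integral over $\ZZ[t]$. As $\mc H$ is normal, $z$ is regular on it. Put $u=t-x$. Each point $y$ of the fiber gives an expansion $z_y\in\ol\QQ[[u]]$, and the $z_y$ are the roots of the minimal polynomial of $z$. Let $A$ be a $G_\QQ$-orbit in the fiber, and set
$$P(X)=\prod_{y\in A}(X-z_y)\in\QQ[[u]][X].$$
It suffices to show that each coefficient $F=\sum_j a_ju^j$ of $P$ is a polynomial in $u$. Then $P$ is a factor over $\QQ(t)$ of the minimal polynomial, so $A$ is the whole fiber.

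We claim that $F\in\mc O_\ell[[u]]$ for each prime $\ell\nmid N$. If $\ell\nmid\Delta(x)$, then $\mc H$ splits over the strictly henselian ring $\mc O_\ell[[u]]$, and every $z_y$ lies in this ring.

Otherwise, by (i), there is exactly one $b$ with $\ell\mid x-b$, and $x-b$ is a uniformizer of $\mc O_\ell$. Put $w=t-b$, so that $\mc O_\ell[[u]]=\mc O_\ell[[w]]$. By Proposition \ref{Ptame}(iii), each component of the pullback of $\mc H$ to $\mc O_\ell[[w]][1/w]$ is obtained by adjoining some $w^{1/e}$. Its fiber at $u=0$ is obtained by adjoining $(x-b)^{1/e}$ to $\mc O_\ell[1/\ell]$, and this is a field by Eisenstein's criterion. Since $A$ is stable under inertia at $\ell$, it is the fiber of a union of components. Thus $P$ is the characteristic polynomial of $z$ on that union. Its coefficients lie in $\mc O_\ell[[w]][1/w]$ and are integral over the normal ring $\mc O_\ell[[w]]$. This proves the claim.

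It follows that $a_j\in\ZZ[1/N]$. By the product formula,
\begin{equation}\label{Eproduct}
|a_j|\prod_{p\mid N}|a_j|_p\ge1\qquad\text{whenever }a_j\ne0.
\end{equation}
On the other hand, each $z_y$ converges on the complex disk $|u|<R_\infty$, which is simply connected and contained in $U(\CC)$. By (ii), it also converges on $|u|_p\le R_p$ for each $p\mid N$. Choose $R<R_\infty$ with $R\prod R_p>1$. Cauchy's estimates show that the left side of (\ref{Eproduct}) is $O\bigl((R\prod R_p)^{-j}\bigr)$. Hence $a_j=0$ for large $j$.
\end{proof}

\section{A tower with two split fibers}\label{Stower}

We now fix $N$ and $\Delta$ for the rest of the paper. Let $a$ be a large integer and $d=2^{a-1}$. Let $N$ be the product of the primes up to $2^{a+6}=128d$, and let $s$ be one more than the number of these primes. Since $s=o(d)$, we can and do choose $a$ so that
\begin{equation}\label{EGS}
d+2ds\le d^2/4.
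\end{equation}
Let $J$ be the set of the $d$ odd integers between $0$ and $2^a$. For $j\in J$ put $j'=j+2^{a+4}$, and let
$$B=\{-j^2,\ -j'^2 : j\in J\},\qquad \Delta(t)=t\prod_{b\in B}(t-b).$$
The difference of two elements of $B\cup\{0\}$ is a product of two nonzero integers of absolute value less than $2^{a+6}$. So the points of $B\cup\{0,\infty\}$ remain distinct modulo every prime $\ell\nmid N$. Note also that $|T|$ is invertible in $\ZZ[1/N]$.

\begin{prop}\label{Ptower}
For every power $n$ of $2$ there is a geometrically connected Galois cover $q_n\colon Y_n\to\PP^1_\QQ$ of degree $n$ such that:
\begin{enumerate}[(i)]
\item It is branched only in $B$, with ramification indices at most $2$.
\item All points above $0$ and above $\infty$ are rational.
\item The normalization $\mc Y_n$ of $\PP^1_{\ZZ[1/N]}$ in $Y_n$ is smooth over $\ZZ[1/N]$, and \'etale over the complement of $B$.
\item For each $p\mid N$, the cover $q_n$ splits over a closed disk in $U_{\CC_p}$ centered at $t=2$, of radius independent of $n$.
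\end{enumerate}
\end{prop}

Let $V=\PP^1_\QQ\setminus B$, and let $\Pi$ be the maximal pro-$2$ quotient of $\pi_1(V_{\ol\QQ},\infty)$. It is generated by $2d-1$ elements $\gamma_1,\dots,\gamma_{2d-1}$. Let $Q$ be the pro-$2$ group with generators $g_j$ and relations $g_j^2=1$, for $j\in J$. Our first step controls the prime $2$. It is the usual rigid patching construction (\cite{Ha}, \cite{Li}).

\begin{lemma}\label{Lpatch}
There is a surjection $\theta\colon\Pi\to Q$ such that every finite cover factoring through $\theta$ has ramification indices at most $2$ and splits over the disk $|t|_2\le1/2$ in $\PP^1_{\CC_2}$.
\end{lemma}

\begin{proof}
For distinct $i,j\in J$, one of $i\pm j$ is $2$ modulo $4$, and the other has valuation at most $a$. Thus $|i^2-j^2|_2\ge2^{-a-1}$, whereas $|j'^2-j^2|_2=2^{-a-5}$. So the disks
$$D_j=\{|t+j^2|_2\le2^{-a-2}\}$$
are disjoint, and $D_j$ contains $-j^2$ and $-j'^2$. Let $W$ be the complement in $\PP^1_{\CC_2}$ of the open disks $|t+j^2|_2<2^{-a-2}$. It is a connected affinoid containing $\infty$ and the disk $|t|_2\le1/2$.

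On $D_j\cap W$, the function $f_j=(t+j'^2)/(t+j^2)$ satisfies $|f_j-1|_2=1/8<|4|_2$. The binomial series therefore splits the double cover $y^2=f_j$ of $D_j$ over $D_j\cap W$.

Let $G$ be a finite quotient of $Q$. Induce this double cover along the homomorphism $\ZZ/2\to G$ given by $g_j$, and use the splitting to glue it to $G\times W$. Doing so for all $j$ gives a $G$-cover of $\PP^1_{\CC_2}$ branched in $B$, which is algebraic by rigid GAGA. It is connected, because the component containing $\{1\}\times W$ is stable under each $g_j$. These covers, pointed by $(1,\infty)$, are compatible as $G$ varies, and they define $\theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Ptower}]
The group $G_\QQ$ acts on $\Pi$, and compatibly on the $\Pi$-torsor of pro-$2$ paths from $\infty$ to $0$. Fix such a path $\eta$ and write $\sigma(\eta)=\eta z_\sigma$. Then $\sigma\mapsto(z_\sigma,\sigma)$ is a continuous homomorphism $G_\QQ\to\Pi\rtimes\Aut(\Pi)$. Let $\Gamma$ be its image.

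The quotient $\Pi/\Phi(\Pi)$ corresponds to the cover obtained by adjoining the square roots of all $(t-b)/(t-b')$, for $b,b'\in B$. These functions take the value $1$ at $\infty$, and their values at $0$ are rational squares. Hence $G_\QQ$ acts trivially on $\Pi/\Phi(\Pi)$, and every $z_\sigma$ lies in $\Phi(\Pi)$. The automorphisms of $\Pi$ that are trivial on $\Pi/\Phi(\Pi)$ form a pro-$2$ group, so $\Gamma$ is a pro-$2$ group.

For $\ell\nmid N$, Proposition \ref{Ptame}(i) shows that every finite cover factoring through $\Pi$ has a model over $\mc O_\ell$ that is \'etale above the sections $0$ and $\infty$. Its fibers above these sections split. So inertia at $\ell$ has trivial image in $\Gamma$. It follows that $\Gamma/\Phi(\Gamma)$ is the Galois group of a subfield of $\QQ(\sqrt{-1},\sqrt p:p\mid N)$, and that $\Gamma$ is generated by the images of $s$ elements $\sigma_1,\dots,\sigma_s$.

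Let $\Lambda$ be the closed normal subgroup of $\Pi$ generated by the $2ds$ elements
$$\sigma_i(\gamma_k)\gamma_k^{-1}\quad\text{and}\quad z_{\sigma_i}\qquad(1\le i\le s,\ 1\le k\le2d-1).$$
All of them lie in $\Phi(\Pi)$. The projection $\Pi\to\Pi/\Lambda$ is unchanged by precomposition with each $\sigma_i$, hence with each $\sigma\in G_\QQ$. The cocycle $z$ then induces a homomorphism $\Gamma\to\Pi/\Lambda$, which is trivial because it kills the generators.

The group $Q/\theta(\Lambda)$ is presented by $d$ generators and $d+2ds$ relations, all in the Frattini subgroup. By (\ref{EGS}) it is infinite. So it has a quotient $G_n$ of order $n$ for every power $n$ of $2$. The surjection $\pi_1(V_{\ol\QQ},\infty)\to G_n$ is $G_\QQ$-invariant. It therefore extends to a homomorphism
$$\pi_1(V,\infty)=\pi_1(V_{\ol\QQ},\infty)\rtimes G_\QQ\to G_n$$
that is trivial on $G_\QQ$. This defines $Y_n$, with rational points above $\infty$. The points above $0$ are rational because every $z_\sigma$ dies in $G_n$. This proves (ii), and (i) follows from Lemma \ref{Lpatch}.

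For (iii), let $\ell\nmid N$. The cover $Y_n$ and the model given by Proposition \ref{Ptame}(i) are geometrically isomorphic, and both have split fiber at $\infty$. A pointed connected cover has no automorphisms, so the isomorphism descends to $\mc O_\ell[1/\ell]$. This gives (iii) at $\ell$.

For (iv) with $p=2$, take the disk $|t-2|_2\le1/4$ and use Lemma \ref{Lpatch}. For odd $p$, take any closed disk in $U_{\CC_p}$ centered at $2$. Every unit on it is a square, so it has no connected \'etale double cover. As $G_n$ is a $2$-group, $q_n$ splits over it.
\end{proof}

\section{Hurwitz covers attached to the tower}\label{Shur}

\subsection{Definition}
Let $n\ge2$ be a power of $2$, and write $q\colon Y\to\PP^1$ for $q_n\colon Y_n\to\PP^1$. Fix a point $y_\infty$ above $\infty$. Let $\mc E_n$ be the set of subsets of $q^{-1}(0)$ with $n/2$ elements. For $E\in\mc E_n$ and a point $t$ of $U$, put
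$$D_E(t)=q^{-1}(t)\cup E\cup\{y_\infty\}.$$
This set has $r=3n/2+1$ points. By Proposition \ref{Ptower}(ii) and (iii), the $D_E(t)$ are the fibers of a divisor in $\mc Y_n\times\mc U$ that is finite \'etale over $\mc U$.

Apply Proposition \ref{Ptame}(ii) to the complement of this divisor and the group $T$. Consider the torsors that are connected and have inertia of order $2$ at every point of $D_E(t)$. These conditions are preserved by Galois conjugation and by continuous deformation over $\CC$, so they single out a union of connected components. We obtain a finite \'etale cover
$$\mc H_E\to\mc U.$$
Its geometric fiber at $t\in U(\QQ)$ is the $G_\QQ$-set of connected $T$-covers of $Y_{\ol\QQ}$ branched exactly at $D_E(t)$, with all ramification indices equal to $2$.

The degree $m=m(n)$ of $\mc H_E$ depends only on $r$ and on the genus $g$ of $Y$, and not on $E$.

\begin{lemma}\label{Ldegree}
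For large $n$ we have $2^n\le m\le C^n$, where $C=|T|^{d+2}$.
\end{lemma}

\begin{proof}
The Hurwitz formula gives $2g\le dn$, and $r\le2n$. So $m\le|T|^{2g+r}\le C^n$. For the lower bound, send the $2g$ handle generators of the fundamental group to $1$, choose $r-r_1$ branch cycles freely in $\mc C$, and complete the tuple using Lemma \ref{Lgroups}(iii). This gives $m\ge165^{r-r_1}/|T|$.
\end{proof}

\subsection{Splitting at the bad primes}
The degree of $\mc H_E$ grows with $n$, so Lemma \ref{Ldisk} cannot usefully be applied to it. We apply the lemma instead to the $T$-covers that it parametrizes.

\begin{prop}\label{Psplit}
For each $p\mid N$ there is $R_p>0$, independent of $n$ and $E$, such that $(\mc H_E)_{\CC_p}$ splits over the disk $|t-2|_p\le R_p$.
\end{prop}

\begin{proof}
We work over $\CC_p$. Let $R$ be the radius in Proposition \ref{Ptower}(iv). The preimage in $Y$ of the disk $|t-2|\le R$ consists of $n$ disks $D_1,\dots,D_n$, each with coordinate $w=q-2$. They contain no point of $E\cup\{y_\infty\}$.

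Let $Z\to Y$ be a $T$-cover in the fiber of $\mc H_E$ at $t=2$. Over $D_i$ it is branched only at $w=0$, with index $2$. Its normalized pullback along $w=v^2$ is thus an \'etale cover of degree $|T|$ of the disk $|v|\le R^{1/2}$. By Lemma \ref{Ldisk}, this pullback splits over $|v|^2\le R'$, where $R'=\kappa^2R$ and $\kappa<1$ depends only on $p$. Hence, over the subdisk $D_i'=\{|w|\le R'\}$, the cover $Z$ is induced from the double cover $v^2=w$ along some injection $\iota_i\colon\ZZ/2\to T$.

Fix $R_p<|4|R'$, and let $D$ be the disk $|\xi|\le R_p$. We construct a $T$-cover of $Y\times D$. Let $Y'$ be the complement in $Y$ of the $n$ open disks $|w|<R'$. Over $Y'\times D$, take the constant family given by $Z$. Over $D_i'\times D$, take the cover induced along $\iota_i$ from
$$v_1^2=w-\xi.$$
On the overlap we have $|w|=R'$, so $|\xi/w|<|4|$, and the formula $v_1=v(1-\xi/w)^{1/2}$ identifies the two covers $T$-equivariantly.

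The glued cover is algebraic over $\mc O(D)$, by relative rigid GAGA \cite{Ko}. Its fiber at $\xi$ is branched at $D_E(2+\xi)$, and its fiber at $\xi=0$ is $Z$. It therefore gives a section of $\mc H_E$ over $|t-2|\le R_p$ passing through $Z$. Since $Z$ was arbitrary, $\mc H_E$ splits over this disk.
\end{proof}

\section{Monodromy}\label{Smono}

In this section we work over $\CC$, and all fundamental groups are topological.

\subsection{Braids on a surface}
Let $Y$ be a compact connected Riemann surface of genus $g$. Let $B_r(Y)$ be the fundamental group of the space of $r$-element subsets of $Y$. By moving branch points, it acts on the isomorphism classes of $G$-covers with a given set of $r$ branch points.

\begin{lemma}\label{Ltransitive}
Let $G$ and $\mc D$ be as in Theorem \ref{TCP}, and suppose that $\mc D$ consists of involutions. If $r$ is large in terms of $G$ alone, then $B_r(Y)$ acts transitively on the connected $G$-covers whose $r$ branch cycles lie in $\mc D$.
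\end{lemma}

\begin{proof}
Choose loops $\alpha_1,\dots,\alpha_{2g}$ that meet only at a base point $o$ and whose complement is an open disk $\Omega$ containing the branch points. After choosing a point above $o$, a cover is described by its monodromy $h_1,\dots,h_{2g}$ along these loops and by branch cycles $c_1,\dots,c_r$. We will deform the cover so that all $h_i=1$. Then the $c_j$ generate $G$ and have product $1$, and Theorem \ref{TCP} finishes the proof.

Suppose $r>2|\mc D|$. Then some $c\in\mc D$ occurs three times among the $c_j$. Braids inside $\Omega$ do not change the $h_i$, and using them we may assume $c_1=c_2=c_3=c$. The first two branch points lie in a small disk over whose boundary the cover is trivial. Erasing them leaves a cover that is still connected, because $c_3=c$.

Carry the small disk around a loop that avoids the other branch points. This conjugates $(c_1,c_2)$ by the monodromy of the loop, and changes nothing else. By connectedness, we can thus place the small disk next to the initial segment of any $\alpha_i$ so that its two branch cycles, read along a short path from $o$, equal any prescribed $c'\in\mc D$. Now move one of the two points across $\alpha_i$. This multiplies $h_i$ by $c'$ and leaves the other $h_k$ unchanged.

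All $r$ branch points are again in $\Omega$, so the procedure can be repeated. Since $\mc D$ generates $G$, we can make every $h_i$ trivial.
\end{proof}

Let $\Sigma$ be the set of connected $T$-covers of $Y$ branched at $r$ given points, with branch cycles in $\mc C$. An embedded arc that joins two branch points and avoids the others defines a \emph{twist} in $B_r(Y)$, in which the two points make one full turn around each other.

\begin{lemma}\label{Lbraid}
If $r$ is larger than an absolute constant, then:
\begin{enumerate}[(i)]
\item The image of $B_r(Y)$ in $\Sym(\Sigma)$ contains $\Alt(\Sigma)$.
\item If two arcs share one endpoint and are otherwise disjoint, then their twists do not commute on $\Sigma$. In particular, every twist acts nontrivially.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{To (i):} Since $\Out(T)=1$, distinct elements of $\Sigma$ correspond to surjections onto $T$ with distinct kernels. By Lemma \ref{Lgroups}(i), six distinct elements give a connected $T^6$-cover. Its branch cycles lie in the conjugacy class $\mc C^6$ of involutions. This class generates $T^6$, which is perfect with trivial Schur multiplier. So $B_r(Y)$ is $6$-transitive on $\Sigma$ by Lemma \ref{Ltransitive}, and Lemma \ref{Lgroups}(ii) applies.

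\emph{To (ii):} Choose standard generators so that the twists act as the squares of the Artin moves $(c,c')\mapsto(cc'c^{-1},c)$ in positions $1,2$ and in positions $2,3$. Label the three involutions of a subgroup $S_3\subset T$ by $\ZZ/3$. The Artin move is then $(i,j)\mapsto(2i-j,i)$, and its square is $(i,j)\mapsto(j,2i-j)$.

By Lemma \ref{Lgroups}(iii), there is a cover with trivial monodromy along the handles, whose first three branch cycles are $(0,0,1)$, and whose other branch cycles generate $T$. Applying the twists in the two orders replaces $(0,0,1)$ by $(0,1,2)$ and by $(1,2,2)$. The other branch cycles do not change. They generate a group with trivial center, so the two resulting covers are not isomorphic.
\end{proof}

\subsection{Monodromy of the Hurwitz covers}
Return to the notation of \S\ref{Shur}, with $n$ large. Fix $x\in U(\CC)$, let $\Sigma_E$ be the fiber of $\mc H_E$ at $x$, and let
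$$\rho_E\colon\pi_1(U(\CC),x)\to\Sym(\Sigma_E)$$
be the monodromy. It factors through the homomorphism to $B_r(Y)$ induced by $t\mapsto D_E(t)$.

\begin{prop}\label{Pfull}
The image of $\rho_E$ contains $\Alt(\Sigma_E)$.
\end{prop}

\begin{proof}
We allow $y_\infty$ to move as well. Put $U'=U(\CC)\cup\{\infty\}$ and $Y^\circ=q^{-1}(U')$, and let
$$M=\{(t,y)\in U'\times Y^\circ: q(y)\ne t\},$$
with base point $(x,y_\infty)$. The map $(t,y)\mapsto q^{-1}(t)\cup E\cup\{y\}$ gives an action of $\pi_1(M)$ on $\Sigma_E$.

First keep $t=x$ fixed. Every loop in $Y\setminus(q^{-1}(x)\cup E)$ based at $y_\infty$ can be moved into $Y^\circ$. So the image of $\pi_1(M)$ in $B_r(Y)$ contains the group $K$ of braids in which only $y_\infty$ moves. This group is the kernel of the map that forgets $y_\infty$ on the pure braid group, so it is subnormal in $B_r(Y)$. It contains a twist. By Lemma \ref{Lbraid}, its image is a nontrivial subnormal subgroup of $\Alt(\Sigma_E)$ or $\Sym(\Sigma_E)$. Hence the image of $\pi_1(M)$ contains $\Alt(\Sigma_E)$.

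The projection $M\to Y^\circ$ is a fiber bundle whose fiber at $y_\infty$ is $U(\CC)$. So the image of $\rho_E$ is normal in the image of $\pi_1(M)$. It is nontrivial, because a simple loop around $\infty$ acts as a twist: one moving point goes around $y_\infty$, and the others go around points that are not branch points. The proposition follows.
\end{proof}

\subsection{Independence}
The set $E$ can be read off from $\rho_E$.

\begin{prop}\label{Pindependent}
The image of $\pi_1(U(\CC),x)$ in $\prod_{E\in\mc E_n}\Sym(\Sigma_E)$ contains $\prod_{E\in\mc E_n}\Alt(\Sigma_E)$.
\end{prop}

\begin{proof}
By Proposition \ref{Pfull}, the commutator subgroup of $\pi_1(U(\CC),x)$ surjects onto each $\Alt(\Sigma_E)$. By Lemma \ref{Lgroups}(i), it suffices to find, for $E\ne E'$, a commutator that lies in $\ker\rho_{E'}$ but not in $\ker\rho_E$. Choose $y\in E\setminus E'$.

There is an embedded arc $\alpha$ in $\PP^1(\CC)\setminus B$, running from $\infty$ through $x$ to $0$, whose lift starting at $y_\infty$ ends at $y$. To see this, take any embedded arc $\alpha_0$ from $\infty$ through $x$ to $0$ that avoids $B$, and let $y_0$ be the endpoint of its lift. Choose a loop $\gamma$ at $0$, avoiding $B\cup\{x,\infty\}$, whose lift leads from $y_0$ to $y$. Extend the motion of $0$ along $\gamma$ to an isotopy of the sphere that fixes $B\cup\{x,\infty\}$. The image of $\alpha_0$ at the end of the isotopy is the required arc.

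Let $\tau$ be the loop that follows $\alpha$ from $x$ toward $\infty$, circles $\infty$, and returns. Let $\lambda$ be the analogous loop around $0$. Both lie in a disk neighborhood of $\alpha$ that avoids $B$. Its preimage in $Y$ consists of $n$ disjoint disks, each containing one point above each of $\infty$, $x$ and $0$. Let $\Omega$ be the one containing $y_\infty$ and $y$.

The braid of $\tau$ is a twist in $\Omega$, and is trivial in the other disks. For the family $D_{E'}(t)$, the braid of $\lambda$ is trivial in $\Omega$, because $y\notin E'$. So $\rho_{E'}([\tau,\lambda])=1$.

For the family $D_E(t)$, the braid of $\lambda$ is a product of twists in distinct disks, one of which is $\Omega$. Thus the braid of $[\tau,\lambda]$ is the commutator of the twists along the two halves of the lift of $\alpha$ to $\Omega$. By Lemma \ref{Lbraid}(ii), $\rho_E([\tau,\lambda])\ne1$.
\end{proof}

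\section{Proof of the main theorem}\label{Sproof}

We first choose the specialization point.

\begin{prop}\label{Ppoint}
There is a positive integer $x$ such that, for all large powers $n$ of $2$, the image of $G_\QQ$ in $\prod_{E\in\mc E_n}\Sym(\Sigma_E)$ contains $\prod_{E\in\mc E_n}\Alt(\Sigma_E)$. Here $\Sigma_E=(\mc H_E)_x(\ol\QQ)$.
\end{prop}

\begin{proof}
Let $R_p$ be as in Proposition \ref{Psplit}. Choose a power $N'$ of $N$ with $|N'|_p\le R_p$ for all $p\mid N$, and consider the integers $x=2+N'k$ with $k\ge1$. For these, the disks $|t-x|_p\le R_p$ and $|t-2|_p\le R_p$ coincide.

The $2d+1$ roots of $\Delta$ are distinct modulo each prime $\ell\nmid N$. So $\ell^2\mid\Delta(x)$ only if $\ell^2\mid x-b$ for some root $b$. For given $\ell$ and $b$, this happens for at most $K/\ell^2+1$ values $k\le K$, and for none unless $\ell=O(\sqrt K)$. Every such $\ell$ exceeds $128d$. The number of excluded $k\le K$ is therefore at most
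$$\frac{2d+1}{128d}K+O(\sqrt K).$$
Hence arbitrarily large $x$ satisfy condition (i) of Proposition \ref{Pspec}. Fix one with $x\prod_{p\mid N}R_p>1$. The roots of $\Delta$ are $0$ and negative integers, so $R_\infty=x$, and condition (iii) holds.

This choice does not involve $n$. For each $n$, the cover $\coprod_{E\in\mc E_n}\mc H_E$ satisfies condition (ii) by Proposition \ref{Psplit}. Propositions \ref{Pspec} and \ref{Pindependent} now give the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}]
By Belyi's theorem \cite{Bel}, there is a three-point cover $\beta\colon\PP^1\to\PP^1$ over $\QQ$ that maps $B\cup\{0,x,\infty\}$ into $\{0,1,\infty\}$. Let $G_\beta$ be its monodromy group. Let $S$ be the set of primes dividing $|T|\,|G_\beta|$, and put $\delta=|T|\deg\beta$. Neither depends on $n$.

For $Z\in\Sigma_E$, let $f_Z$ be the composite
$$Z\longrightarrow Y_n\xrightarrow{\ q_n\ }\PP^1\xrightarrow{\ \beta\ }\PP^1.$$
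It is a three-point cover of degree $\delta n$. Its monodromy group embeds in the iterated wreath product of $T$, the $2$-group $G_n$, and $G_\beta$. This gives (ii).

Since $q_n$ and $\beta$ are defined over $\QQ$, the map $Z\mapsto f_Z$ from $\Sigma_E$ to isomorphism classes of three-point covers is $G_\QQ$-equivariant. We claim that it is injective for large $n$.

An isomorphism $f_Z\cong f_{Z'}$ gives a morphism $Z\cong Z'\to Y_n$ of covers of the last $\PP^1$. This morphism determines $Z'$ as a cover of $Y_n$, and hence as a $T$-cover, because $\Out(T)=1$. As $Z$ is connected, there are at most $n\deg\beta$ such morphisms. So the fibers of $Z\mapsto f_Z$ have at most $n\deg\beta<2^n\le m$ elements. They form a system of blocks for $G_\QQ$, which acts primitively on $\Sigma_E$ by Proposition \ref{Ppoint}. Hence they are singletons, as claimed.

The image $O_E$ of $\Sigma_E$ is thus a $G_\QQ$-orbit isomorphic to $\Sigma_E$. Proposition \ref{Ppoint} gives (iii), which also shows that the $\binom n{n/2}$ orbits $O_E$ are distinct. Lemma \ref{Ldegree} gives the bounds on $m$.
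\end{proof}

\begin{proof}[Proof of Corollary \ref{Cmain}]
Take the field of moduli of one cover in each orbit of Theorem \ref{Tmain}. By (i) and (iii), these are full fields of degree $m$ with pairwise distinct normal closures. By (ii) and Theorem \ref{Tbeckmann}, they are unramified outside $S$. So
$$F_S(m)\ge\binom n{n/2}\ge2^{n/2}.$$
Given a large $X$, let $n$ be the largest power of $2$ with $C^n\le X$. Then $m\le X<C^{2n}$, and $2^{n/2}\ge X^c$ with $c=\log2/(4\log C)$. Since $m\ge2^n$, infinitely many values of $m$ arise as $X$ grows.
\end{proof}

\end{document}
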